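\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Mob}{\mbox{\rm M\"ob}}
\newcommand{\Sone}{\mathbb S}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Kazhdan groups of circle diffeomorphisms]
{Kazhdan groups of circle diffeomorphisms with H\"older continuous derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<1/2$, we construct an infinite group with Kazhdan's property (T) that
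consists of diffeomorphisms of the unit circle with $\alpha$-H\"older continuous derivatives.
By a theorem of Navas, there is no such group for $\alpha \geq 1/2$.
Our group is generated by two M\"obius transformations and one more diffeomorphism,
which is obtained from a self-similar vector field made of layers with a prescribed decay order.
As a consequence, we obtain a non-trivial left-orderable group with property (T).
\end{abstract}

\maketitle

\section{Introduction}\label{1}

The class of groups that can act on the unit circle $\Sone$ depends on the regularity required of the action.
A long-standing problem of this kind concerns Kazhdan's property (T), which for a countable group means that every
isometric action on a Hilbert space has a fixed point. Groups with this property are called Kazhdan groups.
Navas asked in Questions 2 and 3 of \cite{Nav3} whether an infinite Kazhdan group can act faithfully on the circle,
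or on the interval, by homeomorphisms.

The known results point to a negative answer. Actions of higher rank lattices were excluded in increasing generality by
Witte \cite{Wi}, Ghys \cite{Gh}, Burger and Monod \cite{BM}, and Deroin and Hurtado \cite{DH}.
Let $\Diff_+^{1+\alpha}(\Sone)$ be the group of orientation-preserving
diffeomorphisms of $\Sone$ with $\alpha$-H\"older continuous derivatives.
Navas \cite{Nav1} proved that every Kazhdan subgroup of $\Diff_+^{1+\alpha}(\Sone)$ is finite if $\alpha>1/2$.
This remains true for $\alpha=1/2$ (see Bader, Furman, Gelander, and Monod \cite{BFGM} and Section 1 of \cite{Nav3}).
Cornulier \cite{Cor} and Lodha, Matte Bon, and Triestino \cite{LMT} extended the obstruction to piecewise smooth maps.
In the opposite direction, the group $F_2 \ltimes \Z^2$ has the relative property (T) and acts faithfully on the interval,
but it has no faithful action of class $C^1$ there (\cite{Nav2}).
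Optimal exponents have been found for other algebraic conditions, for instance by Kim and Koberda \cite{KK} and
by Escayola and Kleptsyn \cite{EK}. For property (T), we know of no earlier example in any class of differentiability.

In this paper, we answer both questions in the affirmative and show that the exponent $1/2$ in the theorem of Navas is the exact threshold
(Theorem \ref{main}).

\begin{theorem}\label{th1}
Let $\alpha$ be a constant with $0<\alpha<1/2$. Every finite set of orientation-preserving $C^\infty$-diffeomorphisms of $\Sone$
is contained in an infinite subgroup of $\Diff_+^{1+\alpha}(\Sone)$ that has property {\rm (T)} and is generated by three elements.
\end{theorem}

Thus, for $\alpha \in (0,1)$, the group $\Diff_+^{1+\alpha}(\Sone)$ contains an infinite Kazhdan group if and only if $\alpha<1/2$.
The facts on cocycles and smooth diffeomorphisms needed for the proof are collected in Section \ref{2}.

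There is a description of $\Diff_+^{1+\alpha}(\Sone)$ by a decay order, which goes back to
Carleson \cite{Car} and Dyn$'$kin \cite{Dy} and was made quantitative by Matsuzaki \cite{Mat1}.
A circle homeomorphism belongs to this group exactly when it has a quasiconformal extension whose complex dilatation
is $O(t^\alpha)$ at distance $t$ from the circle. The key estimate in Section 4 of \cite{Mat1} divides the dilatation
into layers, one for each scale, in such a way that their contributions to the pre-Schwarzian derivative form a geometric series.
The norm involved is a weighted supremum, so it does not count how many disjoint pieces a layer has.
A Hilbert norm does count them: $n$ pieces of width $1/n$ and height $n^{-\alpha}$ have a bounded weighted supremum,
whereas their hyperbolic $L^2$-norm is of order $n^{1/2-\alpha}$. The boundedness of this quantity for large $\alpha$
underlies the fixed point arguments in \cite{Nav1} and \cite{Mat2}. We exploit its growth for $\alpha<1/2$.

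In Section \ref{3}, we construct a map from a vector field whose layers give a similar geometric series.
The result is a diffeomorphism $\phi \in \Diff_+^{1+\alpha}(\Sone)$ that has arbitrarily prescribed smooth flows on one arc,
and whose $N$-th power consists of $n$ disjoint copies of $\phi$ itself on another arc. Here, $N$ is only of order $n^\alpha$
(Theorem \ref{selfsimilar}).

In Section \ref{4}, we give a criterion for property (T) in terms of word length. By a theorem of Shalom \cite{Sh},
a finitely generated group without property (T) has a non-zero harmonic cocycle, and such a cocycle has size $\sqrt n$ on a random word of length $n$.
The comparison of this growth with the effect of relations is familiar from the work of Gromov \cite{Gr} on random groups.
There are too many words to shorten all of them, so we replace random words with the pseudorandom words of
Impagliazzo, Nisan, and Wigderson \cite{INW}. This leads to the following (Theorem \ref{criterion}).

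\begin{theorem}\label{th2}
For every sufficiently large power $n$ of $2$, there is a set of $\exp(O((\log n)^2))$ words of length $n$ in three generators
with the following property: if all these words represent elements of length less than $\sqrt n/2$
in a group with three generators, then this group has property {\rm (T)}.
\end{theorem}

In Section \ref{5}, we prepare the tools for shortening words. Many diffeomorphisms can be stored in disjoint arcs of a single one and
recovered by commutators. This device is due to Galvin \cite{Gal} for permutations and to Calegari and Freedman \cite{CF} for
homeomorphisms; see also Avila \cite{Av} and Le Roux and Mann \cite{LM}. In those works, the stored elements are given in advance.
Our words contain the very generator in which they have to be stored. The self-similarity of $\phi$ removes this circularity,
at the cost of $N$ letters. We carry this out in Section \ref{6}, where every word in Theorem \ref{th2} is reduced to length
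$O(n^\alpha \log n)$. Lifting the resulting group to the real line, we also obtain the following (Corollary \ref{line}).

\begin{theorem}\label{th3}
There is an infinite Kazhdan group of orientation-preserving homeomorphisms of the interval. Equivalently,
there is a non-trivial left-orderable group with property {\rm (T)}.
\end{theorem}

\section{Harmonic cocycles and smooth diffeomorphisms}\label{2}

In this section, we fix the notation and recall two known theorems in the forms that we will use.
We identify $\Sone$ with $\R/\Z$, write $|y-y'|$ for the distance on it and $|A|$ for the length of an arc $A$, and regard
vector fields as functions. The time-one map of a vector field $X$ is denoted by $\exp X$.
All homeomorphisms and embeddings preserve the orientation, products are compositions, and $[f,g]=fgf^{-1}g^{-1}$.
A homeomorphism is {\it supported} in a set if it is the identity outside this set.
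If $\phi$ is supported in a closed arc $P$ and $\eta:P \to \Sone$ is an embedding, then
$\eta\phi\eta^{-1}$ is extended to $\Sone$ by the identity outside $\eta(P)$.

A {\it cocycle} for a unitary representation $\pi$ of a group $G$ on a Hilbert space $\mathcal H$ is a map
$\beta:G \to \mathcal H$ with $\beta(gh)=\beta(g)+\pi(g)\beta(h)$. It satisfies
$\beta(g^{-1})=-\pi(g)^{-1}\beta(g)$ and $\Vert \beta(gh) \Vert \leq \Vert \beta(g) \Vert+\Vert \beta(h) \Vert$.
Shalom \cite{Sh} proved that a finitely generated group without property (T) has a unitary representation with
non-zero reduced first cohomology (see also Section 3.2 of \cite{BHV}). This has the following standard consequence.

\begin{proposition}\label{harmonic}
Let $G$ be a finitely generated group without property {\rm (T)}, and let $S$ be a finite list consisting of generators of $G$ and their inverses.
Then, there is a non-zero cocycle $\beta$ for some unitary representation of $G$ such that $\sum_{s \in S}\beta(s)=0$.
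\end{proposition}

\begin{proof}
The cocycles for $\pi$ form a Hilbert space with the squared norm $\sum_{s \in S} \Vert \beta(s) \Vert^2$.
For the representation given by Shalom's theorem, the coboundaries are not dense. We take $\beta \neq 0$ orthogonal to them. Then,
$$
0=\sum_{s \in S} \langle \beta(s),\pi(s)\xi-\xi \rangle=-2\Big\langle \sum_{s \in S}\beta(s),\xi \Big\rangle
$$
for every $\xi \in \mathcal H$.
\end{proof}

For an open arc $I$, let $\Diff_c^\infty(I)$ be the group of $C^\infty$-diffeomorphisms of $\Sone$ supported in compact subsets of $I$.
This group is perfect by Thurston \cite{Th}. Burago, Ivanov, and Polterovich \cite{BIP} and Tsuboi \cite{Ts} derived
a uniform bound from this.

\begin{theorem}\label{perfect}
Every element of $\Diff_c^\infty(I)$ is a product of two commutators in $\Diff_c^\infty(I)$.
\end{theorem}

\begin{definition}
A {\it flow map} in $I$ is the time-one map of a $C^\infty$-vector field with compact support in $I$.
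\end{definition}

\begin{proposition}\label{fragment}
Let $I$ be an open arc, and let $h \in \Diff_+^\infty(\Sone)$ satisfy $I \cup h(I)=\Sone$.
Then, every $f \in \Diff_+^\infty(\Sone)$ is a product of eight factors of the form
$[f_1,f_2]$ or $h[f_1,f_2]h^{-1}$, where each of $f_1$ and $f_2$ is a product of eight flow maps in $I$.
\end{proposition}

\begin{proof}
Let $I'=h(I)$. The closed arcs $Q=\Sone-I$ and $Q'=\Sone-I'$ lie in $I'$ and $I$, respectively.
We take a point $y \notin f(Q)$ and $g_1 \in \Diff_c^\infty(I')$ with $g_1(y) \in I$; the identity will do unless $y \in Q$.
There is $g_2 \in \Diff_c^\infty(I)$ that sends a small arc around $g_1(y)$, disjoint from $g_1f(Q)$, onto an arc containing $Q'$.
Then, $g_2g_1f(Q) \subset I'$, so some $g_3 \in \Diff_c^\infty(I')$ agrees with $g_2g_1f$ near $Q$. Hence,
$g_3^{-1}g_2g_1f \in \Diff_c^\infty(I)$, and $f$ is a product of four elements of $\Diff_c^\infty(I)$ or $h\Diff_c^\infty(I)h^{-1}$.

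By Theorem \ref{perfect}, it remains to see that a commutator $[g,g']$ in $\Diff_c^\infty(I)$ is a product of four flow maps.
Let $g$ and $g'$ be supported in a closed arc $K \subset I$, and let $\psi$ be a flow map in $I$ with $\psi(K) \cap K=\emptyset$.
As $\psi g^{-1}\psi^{-1}$ commutes with $g$ and $g'$, we have $[g,g']=[[g,\psi],g']$.
This is a product of four conjugates of $\psi^{\pm 1}$, each of which is a flow map in $I$.
\end{proof}

\section{The decay order of layers and self-similar flows}\label{3}

In this section, we construct the only non-smooth ingredient of our group. We fix $\alpha \in (0,1)$.
Let $P$ be a closed arc, and let $A$ and $A'$ be disjoint closed arcs in the interior of $P$. We set $\kappa=|A|/(2|P|)$.
For every $n \geq 1$, we can choose affine embeddings $\tau_1,\ldots,\tau_n:P \to A$ of slope $\kappa/n$ with mutually disjoint images.

\begin{theorem}\label{selfsimilar}
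Let $N=\lceil 2(n/\kappa)^\alpha \rceil$. For every $C^\infty$-vector field $W_0$ supported in $A'$, there is
$\phi \in \Diff_+^{1+\alpha}(\Sone)$ supported in $A \cup A'$ such that
$$
\phi=\exp W_0 \quad \mbox{on } A'; \qquad \phi^N=\prod_{i=1}^n \tau_i \phi \tau_i^{-1} \quad \mbox{on } A.
$$
\end{theorem}

It is essential that $N$ does not depend on $W_0$. The proof rests on the next lemma, which is an infinitesimal and real
counterpart of Theorem 4.1 in Matsuzaki \cite{Mat1}. We note that $W''$ is the derivative at $\varepsilon=0$ of
the pre-Schwarzian derivative of $\exp(\varepsilon W)$. The hypothesis says that the layer at scale $t_k$,
weighted by this scale, has the decay order $\alpha$ with a geometric gain.

\begin{lemma}\label{layers}
Let $M \geq 0$ and $0<\lambda<1$. For each $k \geq 0$, let $W_k$ be a $C^\infty$-vector field supported in
finitely many disjoint closed arcs of length at most $t_k<1$, and suppose that
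$$
t_k \Vert W_k'' \Vert_\infty \leq M\lambda^k t_k^\alpha.
$$
Then, $W=\sum_{k \geq 0} W_k$ converges in the $C^1$-norm, and $\exp W \in \Diff_+^{1+\alpha}(\Sone)$.
\end{lemma}

\begin{proof}
Both $W_k$ and $W_k'$ vanish at the endpoints of the arcs. Hence, $\Vert W_k \Vert_\infty$ and $\Vert W_k' \Vert_\infty$
are bounded by $M\lambda^k t_k^\alpha$, and the series converges. Moreover,
$$
|W_k'(y)-W_k'(y')| \leq M\lambda^k \min\{t_k^{\alpha-1}|y-y'|,\,2t_k^\alpha\} \leq 2M\lambda^k|y-y'|^\alpha,
$$
where we use the first bound if $|y-y'| \leq t_k$ and the second one otherwise.
Summing over $k$, we see that $W'$ is $\alpha$-H\"older continuous. The flow $\phi_s=\exp(sW)$ is of class $C^1$ and satisfies
$$
\log \phi_s'(y)=\int_0^s W'(\phi_r(y))\,dr.
$$
This shows first that the maps $\phi_s$ for $0 \leq s \leq 1$ are uniformly Lipschitz, and then that $\log \phi_1'$ is $\alpha$-H\"older continuous.
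\end{proof}

\medskip
\noindent
{\it Proof of Theorem \ref{selfsimilar}.}
We define the layers by the recurrence relation
$$
W_{k+1}=\frac{1}{N}\sum_{i=1}^n (\tau_i)_*W_k,
$$
where $(\tau_i)_*W_k$ is equal to $(\kappa/n)\,W_k \circ \tau_i^{-1}$ on $\tau_i(P)$ and to $0$ elsewhere.
Then, $W_k$ is smooth and supported in $n^k$ disjoint arcs of length $t_k=(\kappa/n)^k|P|$, which lie in $A$ for $k \geq 1$.
As the summands have disjoint supports, $\Vert W_{k+1}'' \Vert_\infty=(n/\kappa)N^{-1}\Vert W_k'' \Vert_\infty$. Hence,
$$
t_{k+1}^{1-\alpha}\Vert W_{k+1}'' \Vert_\infty=\frac{(n/\kappa)^\alpha}{N}\,t_k^{1-\alpha}\Vert W_k'' \Vert_\infty
\leq \frac12\, t_k^{1-\alpha}\Vert W_k'' \Vert_\infty.
$$
By Lemma \ref{layers}, the sum $W=\sum_k W_k$ defines $\phi=\exp W \in \Diff_+^{1+\alpha}(\Sone)$.
The vector field $W$ vanishes outside $A \cup A'$, is equal to $W_0$ on $A'$, and satisfies $NW=\sum_i(\tau_i)_*W$ on $A$.
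Taking the time-one maps, we obtain the assertion.
\qed

\section{Sparse sets of words and property (T)}\label{4}

We consider words in the set of six letters $S=\{a^{\pm1},b^{\pm1},x^{\pm1}\}$. Let $B$ be the free group on $a$ and $b$.
For $s \in S$, we define $\bar s \in B$ by $\bar s=1$ if $s=x^{\pm1}$ and by $\bar s=s$ otherwise.

\begin{definition}
The {\it path} of a word $w=s_1 \cdots s_n$ is the sequence $c_0,\ldots,c_n$ in $B$ given by $c_0=1$ and $c_i=\bar s_1 \cdots \bar s_i$.
\end{definition}

The following is the precise form of Theorem \ref{th2}. Condition (2) will bound the powers of $x$ that we have to deal with.

\begin{theorem}\label{criterion}
There is an absolute constant $C_1>0$ such that, for every power $n \geq 64$ of $2$, there are an integer $t \leq C_1 \log n$ and a set
$\Lambda \subset S^n$ satisfying the following:
\begin{enumerate}
\item
$\log |\Lambda| \leq C_1(\log n)^2$;
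\item
the path of each $w \in \Lambda$ takes every value at most $t$ times;
\item
if a group $G$ is generated by three elements $a$, $b$, and $x$, and if every $w \in \Lambda$ represents an element of word length
less than $\sqrt n/2$ with respect to these generators, then $G$ has property {\rm (T)}.
\end{enumerate}
\end{theorem}

The words are produced by the generator of Impagliazzo, Nisan, and Wigderson \cite{INW}. We need its estimate for operators on
a Hilbert space of arbitrary dimension. This is close to the analysis by Rozenman and Vadhan \cite{RV}, and we include the proof.
The symbol $\E$ stands for the average over a finite set.

\begin{lemma}\label{generator}
Let $n=2^J$ with $J \geq 1$. There are a finite set $\Omega$ with $\log|\Omega| \leq C(\log n)^2$ for an absolute constant $C$ and
a map $\omega \mapsto s_1(\omega)\cdots s_n(\omega)$ from $\Omega$ to $S^n$ with the following property.
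For any operators $U_i(s)$ $(1 \leq i \leq n,\ s \in S)$ of norm at most $1$ on a Hilbert space,
$$
\big\Vert \E_{\omega \in \Omega}\, U_1(s_1(\omega)) \cdots U_n(s_n(\omega))-\overline U_1 \cdots \overline U_n \big\Vert \leq n^{-4},
$$
where $\overline U_i=\frac16 \sum_{s \in S}U_i(s)$.
\end{lemma}

\begin{proof}
By Gabber and Galil \cite{GG} (see Theorem 8.2 in \cite{HLW}), every finite set whose cardinality is a square carries an $8$-regular multigraph
whose averaging operator has norm at most $\lambda_0=5\sqrt2/8<1$ on the functions of mean zero.
The same bound holds for functions with values in a Hilbert space, as we see by taking coordinates.
Let $k$ be the least even integer with $\lambda_0^k \leq n^{-5}$.

We define sets $\Omega_j$ of square cardinality and maps $\Omega_j \to S^{2^j}$ inductively.
Let $\Omega_0=S \times S$ with the first projection. Let $\Omega_{j+1}$ be the set of walks of length $k$ in the above graph on $\Omega_j$.
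To a walk from $u$ to $v$, we assign the word of $u$ followed by the word of $v$. Then, $\Omega=\Omega_J$ has
$36 \cdot 8^{kJ}$ elements, and both $k$ and $J$ are $O(\log n)$.

Let $F$ and $F'$ be functions on $\Omega_j$ whose values are operators of norm at most $1$. For unit vectors $\xi$ and $\xi'$,
we apply the bound for the graph to the vector-valued functions $F(u)^*\xi$ and $F'(v)\xi'$. This gives
$$
\big\Vert \E_{\Omega_{j+1}} F(u)F'(v)-(\E_{\Omega_j}F)(\E_{\Omega_j}F') \big\Vert \leq \lambda_0^k \leq n^{-5}.
$$
Let $\varepsilon_j$ be the supremum of the error in the statement for $\Omega_j$ and products of $2^j$ operators.
Taking the products along the two halves of the word as $F$ and $F'$, we obtain $\varepsilon_{j+1} \leq 2\varepsilon_j+n^{-5}$.
As $\varepsilon_0=0$, it follows that $\varepsilon_J \leq 2^J n^{-5}=n^{-4}$.
\end{proof}

\medskip
\noindent
{\it Proof of Theorem \ref{criterion}.}
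We regard $w=s_1\cdots s_n$ as a random word on the set $\Omega$ of Lemma \ref{generator}.
By Kesten \cite{Kes}, the average of the six elements $\bar s$ in the regular representation of $B$ has norm
$\varrho=(1+\sqrt3)/3<1$. Let $t$ be the least integer with $\varrho^t \leq n^{-4}$.
For $0 \leq i<j \leq n$, we apply the lemma with $U_l(s)$ the translation by $\bar s$ on $\ell^2(B)$ for $i<l \leq j$ and
the identity for the other $l$. The matrix coefficient at the unit element shows that $c_i=c_j$ has probability at most
$\varrho^{j-i}+n^{-4}$. We discard the words for which $c_i=c_j$ for some pair with $j-i \geq t$.
They have probability at most $2n^{-2}$. The set $\Lambda$ of the remaining words satisfies (1) and (2).

Suppose that $G$ is generated by $a$, $b$, and $x$ and does not have property (T). We take $\pi$ and $\beta$ as in Proposition \ref{harmonic},
normalized by $\max_{s \in S}\Vert \beta(s) \Vert=1$. Then, $\Vert \beta(g) \Vert$ is at most the word length of $g$. We write
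$$
\beta(w)=\sum_{i=1}^n \xi_i, \qquad \xi_i=\pi(s_1 \cdots s_{i-1})\beta(s_i).
$$
For $i<j$, we have
$$
\langle \xi_j,\xi_i \rangle=\langle \pi(s_{i+1})\cdots\pi(s_{j-1})\beta(s_j),\ \pi(s_i)^{-1}\beta(s_i) \rangle.
$$
We fix a unit vector $e$ and set
$$
U_i(s)=\langle\,\cdot\,,\pi(s)^{-1}\beta(s)\rangle e, \qquad U_j(s)=\langle\,\cdot\,,e\rangle \beta(s),
$$
with $U_l(s)=\pi(s)$ for $i<l<j$ and the identity for the other $l$.
Then, $\langle \xi_j,\xi_i \rangle=\langle U_1(s_1)\cdots U_n(s_n)e,e \rangle$ and $\overline U_j=0$. Hence,
$|\E \langle \xi_j,\xi_i \rangle| \leq n^{-4}$ by Lemma \ref{generator}.
The same lemma for the scalars $U_i(s)=\Vert \beta(s) \Vert^2$ gives $\E \Vert \xi_i \Vert^2 \geq 1/3-n^{-4}$,
because at least two letters have $\Vert \beta(s) \Vert=1$. Therefore,
$$
\E \Vert \beta(w) \Vert^2 \geq \frac n3-\frac1{n^2}.
$$
As $\Vert \beta(w) \Vert \leq n$, the discarded words contribute at most $2$ to this average. Thus, some $w \in \Lambda$ satisfies
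$\Vert \beta(w) \Vert^2 \geq n/3-3 \geq n/4$, and its word length in $G$ is at least $\sqrt n/2$. This proves (3).
\qed

\section{A Schottky group and short words for diffeomorphisms}\label{5}

From now on, we realize $B$ as a Schottky group. We fix four disjoint closed arcs $P_a$, $P_b$, $P_{a^{-1}}$, and $P_{b^{-1}}$
in this cyclic order, and M\"obius transformations $a$ and $b$ of $\Sone$ such that $s(\Sone-\Int P_{s^{-1}})=P_s$
for $s=a^{\pm1},b^{\pm1}$. They generate a free group. For a non-trivial reduced word $u$ with the last letter $s$, we set
$$
P_u=u(\Sone-\Int P_{s^{-1}}).
$$
If $u$ is a proper prefix of $v$, then $P_v \subset \Int P_u$. If neither word is a prefix of the other, then $P_u \cap P_v=\emptyset$.
A word in $a$ and $b$ without inverses is called {\it positive}.

Let $I$ be the component of $\Sone-(P_{a^{-1}} \cup P_{b^{-1}})$ that contains $P_a \cup P_b$.
Then, $u(I) \subset P_u$ for every non-trivial positive word $u$. The element $a^{-1}$ sends $\Sone-I$ into $P_{a^{-1}}$,
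which is sent into $P_b \subset I$ by $b$. Hence, $h=ba^{-1}$ satisfies $I \cup h(I)=\Sone$.

We prepare three claims. The first one finds an arc that is displaced by many given elements and yet is reached by a short word.

\begin{lemma}\label{wandering}
Let $\mathcal C \subset B-\{1\}$ be a finite set closed under inversion, and let $L \geq 1$ satisfy $2^L>|\mathcal C|$.
Then, there is a positive word $\sigma$ of length $2L+1$ such that $c(P_\sigma) \cap P_\sigma=\emptyset$ for every $c \in \mathcal C$.
\end{lemma}

\begin{proof}
We choose a positive word $u$ of length $L$ that is not a prefix of any element of $\mathcal C$, and set $\sigma=uba^L$.
Let $c \in \mathcal C$. As $c^{-1}$ does not begin with $u$, the number $k$ of letters of $\sigma$ that cancel in the product $c\sigma$ is less than $L$.
Let $k'$ be the number of letters of $c$ that survive. The last letter of $\sigma$ survives, so $c(P_\sigma)=P_{c\sigma}$.

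Suppose that this arc meets $P_\sigma$. Then, one of the reduced words $c\sigma$ and $\sigma$ is a prefix of the other.
As $c$ does not begin with $u$, we have $k'<L$. If $k'=k$, then $c\sigma=\sigma$, which is impossible.
If $k'>k$, then the letter at position $L+1+k'-k$ is $b$ in $c\sigma$ and $a$ in $\sigma$.
If $k'<k$, then the letter at position $L+1$ is $a$ in $c\sigma$ and $b$ in $\sigma$. Both cases are contradictory.
\end{proof}

The second claim stores a finite set of smooth diffeomorphisms in one flow, so that each of them is recovered by a word of logarithmic length.

\begin{proposition}\label{storage}
Let $\mathcal F \subset \Diff_+^\infty(\Sone)$ be a finite set, and let $m \geq 1$ satisfy $2^m \geq 128|\mathcal F|$.
Then, there is a $C^\infty$-vector field $W_0$ supported in $P_{ab}$ with the following property.
If a homeomorphism $x_0$ of $\Sone$ agrees with $\exp W_0$ on $P_{ab}$, then every $f \in \mathcal F$ is a word of length at most $C_2m$
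in $a^{\pm1}$, $b^{\pm1}$, and $x_0^{\pm1}$. Here, $C_2$ is an absolute constant.
\end{proposition}

\begin{proof}
We decompose each $f \in \mathcal F$ by Proposition \ref{fragment}. At most $128|\mathcal F|$ flow maps occur.
We list them as $\exp X_z$, where $z$ runs over the positive words of length $m$, setting $X_z=0$ for the unused indices.
For $s \in \{a,b\}$, let $\nu(z,s)=abzs$. The arcs $P_{\nu(z,s)} \subset P_{ab}$ are mutually disjoint. We define
$$
W_0=\sum_{z,s} \nu(z,s)_*X_z.
$$
The term for $(z,s)$ is supported in $\nu(z,s)(I) \subset P_{\nu(z,s)}$. Hence,
the element $y_{z,s}=\nu(z,s)^{-1}x_0\,\nu(z,s)$ agrees with $\exp X_z$ on $\Sone-\Int P_{s^{-1}}$. In other words,
$y_{z,s}=(\exp X_z)\,r_{z,s}$, where $r_{z,s}$ is supported in $P_{s^{-1}}$. This is a word of length $2m+7$.

Let $[f_1,f_2]$ be one of the commutators in the decomposition of $f$. A product of eight elements $y_{z,a}$ gives $f_1r_1$ with
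$r_1$ supported in $P_{a^{-1}}$, and a product of eight elements $y_{z,b}$ gives $f_2r_2$ with $r_2$ supported in $P_{b^{-1}}$.
Because $I$, $P_{a^{-1}}$, and $P_{b^{-1}}$ are mutually disjoint, we have $[f_1r_1,f_2r_2]=[f_1,f_2]$.
Therefore, $f$ is a word of length at most $256(2m+7)+32$.
\end{proof}

The third claim moves a standard row of $n$ copies of a map to arbitrary positions. The conjugating maps do not depend on the map that is copied.

\begin{lemma}\label{rearrange}
Let $\eta_1,\ldots,\eta_n:P_a \to I$ be smooth embeddings with disjoint images. Let $0 \leq k \leq n$, and let
$p_1,\ldots,p_k,q_1,\ldots,q_k \in B$ be such that the $2k$ arcs $p_i(P_a)$ and $q_i(P_a)$ are mutually disjoint.
Then, there are $g_1,g_2 \in \Diff_+^\infty(\Sone)$ with the following property. For any homeomorphisms $\phi$ supported in $P_a$
and $r$ supported in $P_{a^{-1}}$, the map $Y=r\prod_{i=1}^n \eta_i\phi\eta_i^{-1}$ satisfies
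$$
g_1Yg_1^{-1} \cdot g_2Y^{-1}g_2^{-1}=\prod_{i=1}^k p_i\phi p_i^{-1}\prod_{i=1}^k q_i\phi^{-1}q_i^{-1}.
$$
\end{lemma}

\begin{proof}
The union of the $2k$ arcs misses some open arc, so there is $\gamma_0 \in \Diff_+^\infty(\Sone)$ such that
$\gamma_0^{-1}$ sends this union into $I$. We renumber each of the three families
$\{\eta_i\}$, $\{\gamma_0^{-1}p_i\}$, and $\{\gamma_0^{-1}q_i\}$ so that their images of $P_a$ are arranged from left to right in $I$.
To the right of all these images, we choose smooth embeddings $\zeta_{k+1},\ldots,\zeta_n:P_a \to I$ with disjoint images, again from left to right.
An order-preserving smooth embedding of finitely many disjoint closed arcs of $I$ extends to an element of $\Diff_c^\infty(I)$.
Hence, there are $\gamma_1,\gamma_2 \in \Diff_c^\infty(I)$ such that
$$
\gamma_1\eta_i=\gamma_0^{-1}p_i, \quad \gamma_2\eta_i=\gamma_0^{-1}q_i \quad (i \leq k); \qquad
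\gamma_1\eta_i=\gamma_2\eta_i=\zeta_i \quad (i>k)
$$
on $P_a$. The map $r$ commutes with everything supported in $I$. Thus, both $r$ and the copies $\zeta_i\phi\zeta_i^{-1}$ cancel in the product
$\gamma_1Y\gamma_1^{-1}\cdot\gamma_2Y^{-1}\gamma_2^{-1}$. The maps $g_1=\gamma_0\gamma_1$ and $g_2=\gamma_0\gamma_2$ satisfy the required equality.
\end{proof}

\section{The Kazhdan group of circle diffeomorphisms}\label{6}

We now combine the results of the preceding sections. Two applications are given after the proof.

\begin{theorem}\label{main}
Let $0<\alpha<1/2$, and let $\mathcal F_0 \subset \Diff_+^\infty(\Sone)$ be a finite set. Then, there is
$x \in \Diff_+^{1+\alpha}(\Sone)$ such that the group $G=\langle a,b,x \rangle$ contains $\mathcal F_0$ and has property {\rm (T)}.
The group $G$ is infinite, as it contains the free group $B$.
\end{theorem}

\begin{proof}
Let $n$ be a large power of $2$. The constants in the symbol $O$ below may depend on $\alpha$ and $\mathcal F_0$, but not on $n$.
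We first make all the choices that concern smooth maps, and define $x$ only after that.

We take $\Lambda$ and $t$ from Theorem \ref{criterion}. Let $\mathcal C$ be the set of non-trivial elements $c_i^{-1}c_j \in B$, where $c_i$ and $c_j$ lie on the path of
one and the same word of $\Lambda$. Then, $|\mathcal C| \leq (n+1)^2|\Lambda|$. Lemma \ref{wandering} gives a positive word $\sigma$ of length
$O((\log n)^2)$ such that, for each $w \in \Lambda$, the arcs $c(P_\sigma)$ for the distinct values $c$ of the path of $w$ are mutually disjoint.

In the setting of Section \ref{3}, we let $P=P_a$ and $A'=P_{ab}$, and fix a closed arc $A \subset a^2(I) \subset P_{aa}$ independent of $n$.
We have the affine embeddings $\tau_i:P_a \to A$ and the integer $N=O(n^\alpha)$ of Theorem \ref{selfsimilar}.
Let $\eta_i=a^{-2}\tau_i$. These are smooth embeddings of $P_a$ into $I$ with disjoint images.

For $w=s_1\cdots s_n \in \Lambda$ and $c \in B$, let $k_c$ be the sum of the exponents of the letters $s_i=x^{\pm1}$ with $c_i=c$.
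By condition (2) of Theorem \ref{criterion}, we have $|k_c| \leq t$. For $1 \leq j \leq t$, we consider the set
$D_j=\{c \in B \mid |k_c| \geq j\}$, which has at most $n$ elements. For $c \in D_j$, we set
$$
(p_c,q_c)=(c\sigma,\,c\sigma b) \quad \mbox{if } k_c>0; \qquad (p_c,q_c)=(c\sigma b,\,c\sigma) \quad \mbox{if } k_c<0.
$$
The arcs $P_a$ and $b(P_a)=P_{ba}$ are disjoint and lie in $I$, and $\sigma(I) \subset P_\sigma$.
Hence, the arcs $p_c(P_a)$ and $q_c(P_a)$ for $c \in D_j$ are mutually disjoint.
Lemma \ref{rearrange} gives smooth diffeomorphisms $g_1(w,j)$ and $g_2(w,j)$ for these data.

Let $\mathcal F$ consist of $\mathcal F_0$, all the maps $g_1(w,j)$ and $g_2(w,j)$, and the endpoints $c_n \in B$ of the paths of all $w \in \Lambda$. Then,
$$
|\mathcal F| \leq |\mathcal F_0|+(2t+1)|\Lambda|,
$$
so Proposition \ref{storage} applies with $m=O((\log n)^2)$ and gives a vector field $W_0$ supported in $P_{ab}$.
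Let $\phi \in \Diff_+^{1+\alpha}(\Sone)$ be the diffeomorphism of Theorem \ref{selfsimilar} for this $W_0$. We define
$$
x_0=\phi \cdot b\phi^{-1}b^{-1}, \qquad x=\sigma x_0\sigma^{-1}, \qquad G=\langle a,b,x \rangle.
$$
The map $x_0$ is supported in $P_a \cup P_{ba}$ and agrees with $\phi$ on $P_a$, and $x$ is supported in $P_\sigma$.
We denote the word length with respect to $a$, $b$, and $x$ by $|\cdot|_G$.

As $x_0=\exp W_0$ on $P_{ab}$ and $|x_0|_G=O((\log n)^2)$, Proposition \ref{storage} shows that $\mathcal F \subset G$ and
\begin{equation}\label{smoothpart}
|f|_G=O((\log n)^4) \qquad (f \in \mathcal F).
\end{equation}
Next, we consider
$$
Y=a^{-2}x_0^Na^2=a^{-2}\sigma^{-1}x^N\sigma a^2.
$$
On $P_{aa}$, the map $x_0^N=\phi^N$ is equal to $\prod_i \tau_i\phi\tau_i^{-1}$. As $a^{-2}(P_{aa})=\Sone-\Int P_{a^{-1}}$, it follows that
$Y=r\prod_i \eta_i\phi\eta_i^{-1}$ for some $r$ supported in $P_{a^{-1}}$. Thus, $Y$ has the form required in Lemma \ref{rearrange}, and
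\begin{equation}\label{copies}
|Y|_G \leq N+O((\log n)^2).
\end{equation}

Now let $w=s_1\cdots s_n \in \Lambda$. Moving the letters $a^{\pm1}$ and $b^{\pm1}$ to the right, we write $w$ as the product of the conjugates
$c_is_ic_i^{-1}$ for $s_i=x^{\pm1}$, followed by $c_n$. The conjugates for distinct values $c$ are supported in the disjoint arcs $c(P_\sigma)$, so they commute.
Therefore, in the group $G$,
$$
w=\Big(\prod_c c\,x^{k_c}c^{-1}\Big)c_n=e_1 \cdots e_t\,c_n, \qquad e_j=\prod_{c \in D_j} c\,x^{\sgn k_c}c^{-1}.
$$
By the definition of $x$, we have $c\,x^{\sgn k_c}c^{-1}=p_c\phi p_c^{-1}\cdot q_c\phi^{-1}q_c^{-1}$. Hence, Lemma \ref{rearrange} yields
$$
e_j=g_1(w,j)\,Y\,g_1(w,j)^{-1}\cdot g_2(w,j)\,Y^{-1}g_2(w,j)^{-1}.
$$
From \eqref{smoothpart}, \eqref{copies}, and $t=O(\log n)$, we conclude that
$$
|w|_G \leq 2tN+O((\log n)^5)=O(n^\alpha \log n)
$$
uniformly for $w \in \Lambda$. As $\alpha<1/2$, this is less than $\sqrt n/2$ when $n$ is sufficiently large.
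For such $n$, the group $G$ has property (T) by Theorem \ref{criterion}.
\end{proof}

\begin{remark}
The assumption $\alpha<1/2$ is used only in the last comparison. If $\mathcal F_0$ contains an irrational rotation,
then $G$ acts minimally on $\Sone$. We do not know whether $G$ can be chosen to be finitely presented.
\end{remark}

The first application contains Theorem \ref{th3}, because a group of orientation-preserving homeomorphisms of $\R$
is left-orderable and acts on the closed interval obtained by adding the two ends.

\begin{corollary}\label{line}
For every $\alpha \in (0,1/2)$, there is an infinite Kazhdan group of orientation-preserving diffeomorphisms of $\R$ that have
$\alpha$-H\"older continuous derivatives and commute with the unit translation.
\end{corollary}

\begin{proof}
Let $\widetilde G$ be the group of all lifts to $\R$ of the elements of the group $G$ in Theorem \ref{main}.
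It is a finitely generated central extension of $G$ by $\Z$. A central extension of a Kazhdan group has property (T)
if its abelianization is finite (Theorem 1.7.11 in \cite{BHV}). In this case, $\widetilde G$ is the required group.

Otherwise, there is a surjective homomorphism $\chi:\widetilde G \to \Z$. It does not vanish on the central subgroup $\Z$,
because $G$ has a finite abelianization. Hence, the kernel of $\chi$ projects isomorphically onto a subgroup of finite index in $G$.
This kernel is infinite and has property (T).
\end{proof}

The second application returns to the Teichm\"uller space
$T_0^\alpha=\Mob(\Sone) \backslash \Diff_+^{1+\alpha}(\Sone)$, where $\Mob(\Sone)$ is the group of M\"obius transformations of $\Sone$.
By Theorem 1.4 in \cite{Mat1}, this is a complex Banach manifold on which right translations are biholomorphic.

\begin{corollary}\label{teich}
For every $\alpha \in (0,1/2)$, some infinite Kazhdan group acts on $T_0^\alpha$ by biholomorphic automorphisms without a fixed point.
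For every $p>2$, there is an infinite Kazhdan group of circle homeomorphisms each of which has a quasiconformal extension to the unit disk $\D$
whose complex dilatation is $p$-integrable with respect to the hyperbolic area.
\end{corollary}

\begin{proof}
A fixed point of $G$ in $T_0^\alpha$ would conjugate $G$ into $\Mob(\Sone)$. This is impossible, since
$x$ is the identity on an arc, and $x$ is non-trivial because the free group $B$ does not have property (T).
For the second statement, we choose $\alpha \in (1/p,1/2)$. By Theorem 1.1 in \cite{Mat1}, every element of $G$ has a quasiconformal extension
with complex dilatation $\mu(z)=O((1-|z|)^\alpha)$. As $p\alpha>1$, the function $|\mu(z)|^p(1-|z|^2)^{-2}$ is integrable over $\D$.
\end{proof}

\end{document}
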